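\documentclass[12pt,a4paper]{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Cor}[Th]{Corollary}

\theoremstyle{definition}
\newtheorem{Def}[Th]{Definition}
\newtheorem{Note}[Th]{Note}
\newtheorem{Rem}[Th]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathbb D}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Sidon's problem for $L_p$ norms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every real $p>2$ we determine the asymptotic size of the largest set of
frequencies on which the $L_p$ norm is at most $K$ times the $L_2$ norm.
We do this in finite groups, in intervals of integers and for infinite
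sequences. In each case the leading constant is sharp, and the second term is
found up to a factor depending on $p$. For infinite sequences the largest
possible value of $\liminf A(x)/x^{2/p}$ is asymptotic to $K^2/\Gamma(1+2/p)$.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{$\Lambda(p)$ set} is a set of frequencies on whose span the $L_p$ and
$L_2$ norms are equivalent. We ask how large such a set can be when the
constant of the equivalence is prescribed. The case of integers is the one we
care about most, but it is convenient to begin with any orthonormal system.

Throughout the paper $p>2$ is a fixed real number, and
\[ \alpha=2/p,\qquad e(x)=e^{2\pi \mathrm i x},\qquad x_+=\max(x,0). \]
The exponent conjugate to $r$ is denoted by $r'$.

\begin{Def}
Let $(\varphi_i)_{i\in I}$ be an orthonormal system on a probability space,
with $|\varphi_i|\le 1$. The \emph{$\Lambda(p)$ constant} $K_p(A)$ of a set
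$A\subset I$ is the least $K$ such that
\[ \Big\|\sum_{i\in A}a_i\varphi_i\Big\|_p\le K\Big(\sum_{i\in A}|a_i|^2\Big)^{1/2} \]
for all finitely supported complex coefficients. For sets of integers the
system is $e(ix)$, $i\in\Z$, on $\T=\R/\Z$. The elements of a finite
commutative group are regarded as characters of the dual group.
\end{Def}

A set is a \emph{$g$-Sidon set} if every element of the group has at most $g$
ordered representations $a_1+a_2$. Squaring a trigonometric polynomial and
applying the Cauchy--Schwarz inequality to each coefficient, we see that such a
set has $K_4(A)^4\le g$. In the same way, a bound $g$ on the number of ordered
representations with $h$ summands gives $K_{2h}(A)^{2h}\le g$. So $K^p$ plays
the role of $g$.

\subsection{The background: $\Lambda(p)$ sets in an interval}
It was this application to $L_p$ norms that led Sidon, in 1932, to ask how
large a $g$-Sidon subset of $\{1,\dots,N\}$ can be. Cilleruelo, Ruzsa and
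Vinuesa \cite{CRV} proved that the answer is $(\sigma+o(1))\sqrt{gN}$, when
first $N$ and then $g$ tend to infinity. Here $\sigma$ is the constant of
Schinzel and Schmidt \cite{SS}, the supremum of $\int f$ over the functions
$f\ge0$ supported in $[0,1]$ with $f*f\le1$. No such theorem is known for three
or more summands, and when $p$ is not an even integer there is no
representation function to work with. We go back to the analytic question.

\begin{Def}
For $K\ge1$ let
\[ \beta_p(K,N)=\max\{|A|: A\subset\{1,\dots,N\},\ K_p(A)\le K\}, \]
and put
\[ \underline\beta_p(K)=\liminf_{N\to\infty}\frac{\beta_p(K,N)}{N^{2/p}},\qquad
   \overline\beta_p(K)=\limsup_{N\to\infty}\frac{\beta_p(K,N)}{N^{2/p}}. \]
\end{Def}

The order of magnitude of these quantities was the subject of Rudin's
$\Lambda(p)$ problem, which was solved by Bourgain. Other proofs are due to
Talagrand \cite{Ta} and, recently, to Burstein, Iosevich and Krause
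\cite{BIK1}. For large $K$ these works and \cite{CRV} yield the following.

\smallskip
\begin{center}\begin{tabular}{lll}
$\overline\beta_p(K)/K^2$ & $\ll_p1$ & (W. Rudin, \cite{Ru})\\[2pt]
$\underline\beta_p(K)/K^2$ & $\gg_p1$ for even $p$ & (W. Rudin, \cite{Ru})\\[2pt]
 & $\gg_p1$ for all $p>2$ & (J. Bourgain, \cite{Bo})\\[2pt]
 & $\ge\sigma+o(1)$ for $p=4$ & (\cite{CRV}).
\end{tabular}\end{center}
\smallskip

We close the gap for every $p$. As in \cite{CRV}, the constant comes from a
continuous problem. Call a finite nonnegative Borel measure $\mu$ on $\R$
\emph{admissible} if
\begin{equation}\label{adm}
\Big(\int_\R\Big|\int g(y)e(ty)\,d\mu(y)\Big|^p dt\Big)^{1/p}
\le\Big(\int|g|^2\,d\mu\Big)^{1/2}
\end{equation}
for all $g\in L_2(\mu)$, and define
\[ \sigma_p=\sup\{\mu([0,1]):\ \mu\text{ is admissible and supported in }[0,1]\}. \]

In the three theorems below, $C_p$ is a constant that depends only on $p$.

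\begin{Th}\label{interval}
For every $p>2$ and $K\ge1$,
\[ \sigma_p\,(K^p-C_p)_+^{2/p}\le\underline\beta_p(K)\le\overline\beta_p(K)
   \le\sigma_p\,(K^p-1)^{2/p}. \]
In particular,
\[ \lim_{K\to\infty}\frac{\underline\beta_p(K)}{K^2}
  =\lim_{K\to\infty}\frac{\overline\beta_p(K)}{K^2}=\sigma_p. \]
\end{Th}

Thus the relative error has the exact order $K^{-p}$, which corresponds to
$1/g$. We will see in Remark \ref{bounds} that
\begin{equation}\label{sigmabounds}
\frac1{\Gamma(1+2/p)}\le\sigma_p\le\lceil p/2\rceil^{2/p}.
\end{equation}

\subsection{Infinite $\Lambda(p)$ sets}
For a set $A$ of positive integers let $A(x)$ be the number of its elements up
to $x$. Erd\H os proved that every infinite $2$-Sidon set has
$\liminf A(x)/\sqrt x=0$ (see \cite{HR}), and it is a well known open problem
whether this holds for every $g$. In contrast, by the Littlewood--Paley theorem
finite $\Lambda(p)$ sets can be placed in consecutive dyadic intervals, which
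gives infinite ones with $A(x)\gg x^{2/p}$. This costs a constant factor. We
find the true constant, and here it is explicit.

\begin{Def}
Let $\gamma_p(K)$ be the supremum of $\liminf_{x\to\infty}A(x)/x^{2/p}$ over all
sets $A$ of positive integers with $K_p(A)\le K$.
\end{Def}

\begin{Th}\label{infinite}
For every $p>2$ and $K\ge1$,
\[ \frac{(K^p-C_p)_+^{2/p}}{\Gamma(1+2/p)}\le\gamma_p(K)
   \le\frac{(K^p-1)^{2/p}}{\Gamma(1+2/p)}. \]
Moreover, there is a set with $K_p(A)\le K$ for which $A(x)/x^{2/p}$ converges
to the lower bound.
\end{Th}

For $p=4$ the constant is $1/\Gamma(3/2)=2/\sqrt\pi=1.1283\dots$. Schinzel and
Schmidt had conjectured this value for $\sigma$, but Matolcsi and Vinuesa
\cite{MV} showed that $\sigma\ge1.1509$. So the number that fails for finite
$g$-Sidon sets is the correct one for infinite $\Lambda(4)$ sets.

\subsection{$\Lambda(p)$ sets in finite groups}
In a finite group the leading constant is $1$. The construction needs no group
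structure, so it gives Bourgain's theorem with the asymptotically best
constant.

\begin{Th}\label{group}
Let $K\ge1$ and $n\ge n_0(p,K)$. Every orthonormal system of $n$ functions
bounded by $1$ has a subset $A$ with $K_p(A)\le K$ and
\[ |A|^{p/2}\ge(K^p-C_p)\,n. \]
On the other hand, if $A$ is a subset of a commutative group of order $n$ and
$K_p(A)\le K$, then $|A|^{p/2}\le(K^p-1+o(1))\,n$ as $n\to\infty$.
\end{Th}

All three constructions rest on one principle. If a set is sampled at random
from a weight of the critical size, then the $p$-th power of its $\Lambda(p)$
constant exceeds that of the weight by a bounded amount.

Several ingredients are borrowed. Greedy approximation was used in this subject
by Burstein, Iosevich and Krause \cite{BIK1,BIK2}, and Proposition \ref{sample}
is an estimate of restricted isometry type, as in \cite{HaR,BIK2}. Splitting a
function according to its height, and using an auxiliary exponent larger than
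$p$, are devices of Talagrand \cite{Ta}. For infinite sets we need a
contractive inequality for Hardy spaces that comes from the work of Kulikov
\cite{Ku} and Llinares \cite{Ll}. What we add is the transfer from weights to
sets without loss in the main term, and the solution of the three extremal
problems.

\begin{Note}
We do not bound the representation functions of our sets, and the combinatorial
problems mentioned above remain open. We also do not decide whether
$\underline\beta_p(K)=\overline\beta_p(K)$ for fixed $K$, or whether the
inequality $\sigma\le\sigma_4$, which follows from \cite{CRV} and Theorem
\ref{interval}, is strict.
\end{Note}

Section 2 contains the three upper estimates. In Section 3 we prove a sampling
inequality, and in Section 4 we deduce the transfer principle and Theorem
\ref{group}. Sections 5 and 6 supply the weights for Theorems \ref{interval}
and \ref{infinite}.

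\section{Upper estimates}

In each case we test the definition on a function with a high and narrow peak.
The term $-1$ is the contribution of the rest of the function.

\begin{Lemma}\label{peak}
Let $f$ be a function on a probability space with $\|f\|_2=1$ and
$\|f\|_p\le K$, and let $E$ be a set of measure $\tau$. Then
\[ \int_E|f|^p\le K^p-(1-K^2\tau^{1-\alpha})_+^{p/2}. \]
The right side tends to $K^p-1$ as $\tau\to0$.
\end{Lemma}

\begin{proof}
H\"older's inequality gives $\int_E|f|^2\le K^2\tau^{1-\alpha}$, and also
$\int_{E^c}|f|^p\ge\big(\int_{E^c}|f|^2\big)^{p/2}$.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{group}]
Let $f$ be the sum of the characters in $A$, divided by $|A|^{1/2}$, and let
$E=\{0\}$. Then $\tau=1/n$ and $\int_E|f|^p=|A|^{p/2}/n$.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{interval}]
Let $0<\lambda<\overline\beta_p(K)$. For infinitely many $N$ there is a set
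$A_N\subset\{1,\dots,N\}$ with $K_p(A_N)\le K$ and $|A_N|\ge\lambda N^\alpha$.
Let $\mu_N$ be the uniform probability measure on $\{a/N:a\in A_N\}$. Passing
to a subsequence, we may assume that $\mu_N$ converges weakly to a probability
measure $\mu$ on $[0,1]$.

Take a continuous $g$ with $\int|g|^2d\mu=1$, and for large $N$ put
\[ f_N(x)=\Big(\sum_{a\in A_N}|g(a/N)|^2\Big)^{-1/2}\sum_{a\in A_N}g(a/N)e(ax). \]
The functions $|A_N|^{-1/2}f_N(t/N)$ are uniformly bounded and converge
pointwise to $G(t)=\int g(y)e(ty)\,d\mu(y)$. Hence, for fixed $L$,
\[ \int_{-L/N}^{L/N}|f_N|^p=\frac{|A_N|^{p/2}}N\Big(\int_{-L}^L|G|^p+o(1)\Big). \]
We apply Lemma \ref{peak}, let $N\to\infty$ and then $L\to\infty$, and obtain
\[ \lambda^{p/2}\int_\R|G|^p\le K^p-1. \]
Taking $g=1$ we see that $K>1$. By density and Fatou's lemma, the inequality
holds for every unit vector $g\in L_2(\mu)$. This says that
$\lambda(K^p-1)^{-\alpha}\mu$ is admissible, so
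$\lambda\le\sigma_p(K^p-1)^\alpha$.
\end{proof}

For $s>0$ define the numbers $c_s(j)$ by
\[ (1-z)^{-s}=\sum_{j\ge0}c_s(j)z^j,\qquad\text{so that}\qquad
   c_s(j)=\frac{\Gamma(j+s)}{\Gamma(s)\,j!}\sim\frac{j^{s-1}}{\Gamma(s)}. \]
The norms of a function analytic in the closed unit disc are taken on the unit
circle, with its probability measure $m$.

\begin{proof}[Proof of the upper bound in Theorem \ref{infinite}]
Suppose that $K_p(A)\le K$ and $0<\lambda<\liminf A(x)/x^\alpha$. Then
$A(j)\ge\lambda\Gamma(1+\alpha)c_{1+\alpha}(j)$ for large $j$. So, as
$r\to1^-$,
\begin{equation}\label{abel}
S:=\sum_{a\in A}r^{2a}=(1-r^2)\sum_jA(j)r^{2j}
\ge\frac{\lambda\Gamma(1+\alpha)+o(1)}{(1-r^2)^{\alpha}}.
\end{equation}
The function $h(z)=S^{-1/2}\sum_{a\in A}r^az^a$ satisfies $\|h\|_2=1$,
$\|h\|_p\le K$ and $h(r)=S^{1/2}$. By Cauchy's formula,
\[ h(r)(1-r^2)^{\alpha-1}
   =\int h(\zeta)\frac{(1-r\zeta)^{\alpha-1}}{1-r\bar\zeta}\,dm(\zeta). \]
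Let $P_r(\zeta)=(1-r^2)/|1-r\zeta|^2$ be the Poisson kernel, and let $E$ be the
arc of measure $\sqrt{1-r}$ centered at $1$. Since $2-\alpha=2/p'$, the last
identity gives
\[ (1-r^2)^{1/p}S^{1/2}\le\int|h|P_r^{1/p'}dm
   \le\Big(\int_E|h|^pdm\Big)^{1/p}+K\Big(\int_{E^c}P_r\,dm\Big)^{1/p'}. \]
The last term tends to $0$. Now \eqref{abel} and Lemma \ref{peak} show that
$\lambda\Gamma(1+\alpha)\le(K^p-1)^\alpha$.
\end{proof}

\section{A sampling inequality}

From now on we work on the dual side. Write $\wh F(i)=\int F\bar\varphi_i$. For
a set $A$, and for a nonnegative weight $\delta=(\delta_i)$, put
\[ \|\wh F\|_A=\Big(\sum_{i\in A}|\wh F(i)|^2\Big)^{1/2},\qquad
   \|\wh F\|_\delta=\Big(\sum_i\delta_i|\wh F(i)|^2\Big)^{1/2}. \]
By duality, $K_p(A)$ is the least $K$ such that $\|\wh F\|_A\le K\|F\|_{p'}$
for all $F\in L_{p'}$.

\begin{Def}
The $\Lambda(p)$ constant $K_p(\delta)$ of a weight is the least $K$ such that
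$\|\wh F\|_\delta\le K\|F\|_{p'}$ for all $F\in L_{p'}$. If all
$\delta_i\le1$, the \emph{random set with weight $\delta$} contains each $i$
with probability $\delta_i$, independently.
\end{Def}

We fix the auxiliary exponent
\[ q=2p,\qquad\text{so that}\qquad 1<q'<p'<2. \]
In this section the system is $\varphi_1,\dots,\varphi_n$, with $n\ge2$.

We first show that the sequence $\wh F$ can be described approximately by
short words. For $g\in L_q$ let $\Psi(g)=\frac12\|g\|_q^2$ and
$Jg=\|g\|_q^{2-q}|g|^{q-2}g$, with $J0=0$. We use the standard smoothness
inequality
\begin{equation}\label{smooth}
\Psi(g+h)\le\Psi(g)+\re\int(Jg)\bar h+\frac{q-1}2\|h\|_q^2.
\end{equation}
It follows from Taylor's formula. Indeed, if $g+th\ne0$ for all real $t$, then
by H\"older's inequality
\[ \frac{d^2}{dt^2}\Psi(g+th)\le(q-1)\|g+th\|_q^{2-q}\int|g+th|^{q-2}|h|^2
   \le(q-1)\|h\|_q^2, \]
and otherwise $\Psi(g+th)$ is a quadratic polynomial in $t$ with second
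derivative $\|h\|_q^2$.

Our alphabet has $4n+1$ letters: a separator, and the pairs $(i,\omega)$ with
$1\le i\le n$ and $\omega^4=1$. An occurrence of $(i,\omega)$ in a word has
\emph{level} $\ell$ if it is preceded by exactly $\ell-1$ separators. To a word
$w$, of length $|w|$, we attach
\[ g_w=\frac1{q-1}\sum2^{-\ell}\omega\varphi_i\qquad\text{and}\qquad
   v_w=\wh{Jg_w}. \]
The sum is over all occurrences of pairs $(i,\omega)$ in $w$, and $\ell$ is the
level of the occurrence. The sequence $v_w$ depends on nothing but the word.

\begin{Lemma}\label{words}
If $\|F\|_{q'}\le1$, there are words $w_1,w_2,\dots$ such that $w_\ell$ has
exactly $\ell$ separators,
\[ \max_i|\wh F(i)-v_{w_\ell}(i)|\le2^{1-\ell}\qquad\text{and}\qquad
   \sum_{\ell\ge1}4^{-\ell}|w_\ell|\le2q. \]
\end{Lemma}

\begin{proof}
We start with the empty word and extend it in stages $\ell=1,2,\dots$. In stage
$\ell$, as long as the current word $w$ satisfies
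\[ \re\big(\bar\omega\,(\wh F(i)-v_w(i))\big)>2^{-\ell} \]
for some $(i,\omega)$, we append such a letter. When there is none, we append a
separator and call the result $w_\ell$. At that moment the real and imaginary
parts of each $\wh F(i)-v_w(i)$ have absolute value at most $2^{-\ell}$, which
gives the first estimate.

To count the steps, consider $\Phi(g)=\re\int F\bar g-\Psi(g)$. We have
$\Phi(0)=0$ and $\Phi(g)\le\|g\|_q-\frac12\|g\|_q^2\le\frac12$. A step of stage
$\ell$ adds $h=2^{-\ell}\omega\varphi_i/(q-1)$ to $g_w$. By \eqref{smooth}, it
increases $\Phi(g_w)$ by at least
\[ \re\int(F-Jg_w)\bar h-\frac{q-1}2\|h\|_q^2\ge\frac{4^{-\ell}}{2(q-1)}. \]
So each stage ends after a finite number $k_\ell$ of steps, and
$\sum4^{-\ell}k_\ell\le q-1$. Since $|w_\ell|=\ell+k_1+\dots+k_\ell$, we get
$\sum4^{-\ell}|w_\ell|\le\frac49+\frac43(q-1)\le2q$.
\end{proof}

\begin{Prop}\label{sample}
Let $A$ be the random set with weight $\delta$, and let $s>0$ and $R\ge8$. With
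probability at least $1-1/n$, every $F\in L_{q'}$ satisfies
\[ \|\wh F\|_A^2\le\frac{e^s-1}s\Big(1-\frac4R\Big)^{-2}\|\wh F\|_\delta^2
   +\frac{30qR^2\log n}s\,\|F\|_{q'}^2. \]
\end{Prop}

\begin{proof}
If $0\le u(i)\le1$ for all $i$, then by convexity
\[ \E\exp\Big(s\sum_{i\in A}u(i)\Big)\le\exp\Big((e^s-1)\sum_i\delta_iu(i)\Big), \]
and Markov's inequality gives
\begin{equation}\label{chernoff}
\PP\Big(\sum_{i\in A}u(i)>\frac{e^s-1}s\sum_i\delta_iu(i)+\frac ys\Big)\le e^{-y}.
\end{equation}

For a word $w$ with exactly $\ell\ge1$ separators, define
\[ u_w(i)=\int_{R2^{-\ell}}^{R2^{1-\ell}}2t\,
   \mathbf 1\big[\,|v_w(i)|>t-2^{1-\ell}\,\big]\,dt. \]
Then $0\le u_w(i)\le3R^24^{-\ell}$. We apply \eqref{chernoff} to
$u_w/(3R^24^{-\ell})$ with $y=5|w|\log n$. As $(4n+1)(n+1)\le n^5$, the
probabilities of failure add up to at most
$\sum_{k\ge1}(4n+1)^kn^{-5k}\le1/n$. So, with probability at least $1-1/n$,
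\begin{equation}\label{allwords}
\sum_{i\in A}u_w(i)\le\frac{e^s-1}s\sum_i\delta_iu_w(i)
+\frac{15R^2\log n}s\,4^{-\ell}|w|
\end{equation}
for all these words at once.

Now let $\|F\|_{q'}=1$, and take the words of Lemma \ref{words}. For
$R2^{-\ell}<t\le R2^{1-\ell}$ we have the implications
\[ |\wh F(i)|>t\ \Longrightarrow\ |v_{w_\ell}(i)|>t-2^{1-\ell}
   \ \Longrightarrow\ |\wh F(i)|>(1-4/R)\,t. \]
These ranges of $t$ partition $(0,R]$, and $|\wh F(i)|\le1$. Integrating
against $2t\,dt$, we find that
\[ |\wh F(i)|^2\le\sum_{\ell\ge1}u_{w_\ell}(i)\le(1-4/R)^{-2}|\wh F(i)|^2. \]
It remains to add \eqref{allwords} over $w=w_1,w_2,\dots$ and to use
$\sum4^{-\ell}|w_\ell|\le2q$.
\end{proof}

\section{Construction in orthonormal systems}

A large value of $s$ in Proposition \ref{sample} removes the logarithm, and a
small value makes the first coefficient close to $1$. We can have both
advantages by using one value for the low part of $F$ and the other for the
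high part.

Suppose that $\|F\|_{p'}=1$. By \emph{cutting $F$ at height $T$} we mean
writing $F=F_1+F_2$, where $F_1=F\,\mathbf 1[\,|F|\le T\,]$. Then
\begin{equation}\label{cut}
\|F_1\|_2^2\le T^{2-p'},\qquad\|F_2\|_{q'}\le T^{1-p'/q'},\qquad
\|F_1\|_{p'}^{p'}+\|F_2\|_{p'}^{p'}=1.
\end{equation}
Note that $2-p'>0$ and $1-p'/q'<0$.

We also record a trivial bound. A function in the span of
$\varphi_1,\dots,\varphi_n$ satisfies $\|f\|_\infty\le\sqrt n\,\|f\|_2$, and
hence $\|f\|_p^2\le n^{1-\alpha}\|f\|_2^2$. Therefore
\begin{equation}\label{trivial}
K_p(\delta)^2\le n^{1-\alpha}\max_i\delta_i.
\end{equation}

\begin{Prop}\label{transfer}
There is a constant $B=B(p)$ with the following property. For every $\lambda>0$
there are numbers $\eta_n=\eta_n(p,\lambda)$, tending to $0$, such that if the
system has $n\ge2$ functions and $\delta_i\le\min(1,\lambda n^{\alpha-1})$,
then with probability at least $1-2/n$ the random set with weight $\delta$
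satisfies
\begin{equation}\label{three}
\|\wh F\|_A\le\|\wh F\|_\delta+B\|F\|_{q'}+\eta_n\|F\|_{p'}
\qquad\text{for all }F\in L_{p'}.
\end{equation}
\end{Prop}

\begin{proof}
Put $\varepsilon=(1-\alpha)/4$ and $B^2=1920q/\varepsilon$. With probability at
least $1-2/n$, the conclusion of Proposition \ref{sample} holds for both pairs
\[ (s,R)=(\varepsilon\log n,\ 8)\qquad\text{and}\qquad
   (s,R)=(1/\log n,\ 8+\log n). \]
Let $\|F\|_{p'}=1$, and cut $F$ at the height $T$ given by
$T^{2-p'}=n^{2\varepsilon}$. By Bessel's inequality and \eqref{cut},
\[ \|\wh F_1\|_\delta^2\le\lambda n^{-4\varepsilon}\|F_1\|_2^2
   \le\lambda n^{-2\varepsilon}. \]

We use the first pair for $F_1$. Since $(e^s-1)/s\le e^s=n^\varepsilon$,
\[ \|\wh F_1\|_A^2\le4\lambda n^{-\varepsilon}+B^2\|F\|_{q'}^2. \]

We use the second pair for $F_2$, and get
\[ \|\wh F_2\|_A^2\le(1+o(1))\|\wh F_2\|_\delta^2+O(\log^4n)\,\|F_2\|_{q'}^2. \]
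By \eqref{cut}, $\|F_2\|_{q'}$ is at most a fixed negative power of $n$. Also
$\|\wh F_2\|_\delta\le\|\wh F\|_\delta+\sqrt\lambda\,n^{-\varepsilon}$, and
$\|\wh F\|_\delta\le\sqrt\lambda$ by \eqref{trivial}. Hence
$\|\wh F_2\|_A\le\|\wh F\|_\delta+o(1)$. All the errors are bounded in terms of
$n$, $p$ and $\lambda$ alone, and the triangle inequality gives \eqref{three}.
\end{proof}

The first two terms in \eqref{three} are large for different kinds of
functions. The next lemma uses this to add the constants in the $p$-th power.
The system may be finite or infinite.

\begin{Lemma}\label{powers}
Suppose that $K_p(\delta)\le D$, that $\delta_i\le\eta$ for all $i$, and that
\[ \|\wh F\|_A\le\|\wh F\|_\delta+B'\|F\|_{q'}+\eta\|F\|_{p'}
   \qquad\text{for all }F\in L_{p'}. \]
Then $K_p(A)\le(D^p+B'^p)^{1/p}+o(1)$ as $\eta\to0$, where the error depends
only on $\eta$, $p$ and $B'$.
\end{Lemma}

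\begin{proof}
Let $\|F\|_{p'}=1$, and cut $F$ at the height given by $T^{2-p'}=\eta^{-1/2}$.
Bessel's inequality gives $\|\wh F_1\|_\delta\le\eta^{1/4}$. We apply the
hypothesis to each part, using $\|F_1\|_{q'}\le\|F_1\|_{p'}$ and \eqref{cut}:
\begin{align*}
\|\wh F_1\|_A&\le B'\|F_1\|_{p'}+\eta^{1/4}+\eta,\\
\|\wh F_2\|_A&\le D\|F_2\|_{p'}+B'T^{1-p'/q'}+\eta.
\end{align*}
By H\"older's inequality and the last relation in \eqref{cut}, the two main
terms add up to at most $(D^p+B'^p)^{1/p}$.
\end{proof}

Together, Proposition \ref{transfer} and Lemma \ref{powers} give the principle
announced in the introduction. (By \eqref{trivial}, the constants $K_p(\delta)$
that occur in it are bounded.)

\begin{Cor}\label{principle}
Fix $\lambda>0$. If the system has $n$ functions and
$\delta_i\le\lambda n^{\alpha-1}$, then, as $n\to\infty$, the random set with
weight $\delta$ satisfies
\[ K_p(A)^p\le K_p(\delta)^p+B^p+o(1) \]
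with probability at least $1-2/n$. The error depends only on $n$, $p$ and
$\lambda$, and $B$ depends only on $p$.
\end{Cor}

We will take $C_p=(LB)^p+2$, where $L=L(p)\ge1$ is the Littlewood--Paley
constant in \eqref{LP} below. All the lower bounds are trivial if
$K^p\le C_p$, so from now on we assume that $K^p>C_p$.

\begin{proof}[Proof of the lower bound in Theorem \ref{group}]
Let $\lambda=(K^p-B^p-1)^\alpha$, and take the constant weight
$\delta_i=\lambda n^{\alpha-1}$. By \eqref{trivial} we have
$K_p(\delta)^p\le K^p-B^p-1$. With probability tending to $1$, Corollary
\ref{principle} gives $K_p(A)\le K$, and Chebyshev's inequality gives
$|A|=(\lambda+o(1))n^\alpha$. Since $\lambda^{p/2}\ge K^p-C_p+1$, this proves
the theorem.
\end{proof}

\section{From measures to sets of integers}

For $F\in L_1(\R)$ let $\mathcal FF(y)=\int F(t)e(-ty)\,dt$. By duality,
condition \eqref{adm} is equivalent to
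\[ \int|\mathcal FF|^2d\mu\le\|F\|_{p'}^2
   \qquad\text{for all }F\in L_1(\R)\cap L_{p'}(\R). \]
From this form it is clear that translates of an admissible measure, and
averages of these translates, are admissible. Applying it to
$\rho^{-1}F(t/\rho)$, we also get
\begin{equation}\label{dilate}
\rho^\alpha\int|\mathcal FF(\rho y)|^2d\mu(y)\le\|F\|_{p'}^2\qquad(\rho>0).
\end{equation}

\begin{Lemma}\label{density}
The constant $\sigma_p$ is the supremum of $\int f$ over the smooth functions
$f\ge0$, with support in $(0,1)$, for which $f(y)\,dy$ is admissible.
\end{Lemma}

\begin{proof}
Let $\mu$ be admissible and supported in $[0,1]$, and let $0<\rho<1$. By
\eqref{dilate}, the image of $\rho^\alpha\mu$ under $y\mapsto\rho y$ is
admissible. Its convolution with a smooth probability density supported in
$(0,1-\rho)$ is a function of the required kind, with integral
$\rho^\alpha\mu([0,1])$. Now let $\rho\to1$.
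\end{proof}

Next we pass from the line to the circle. This is done by opening the circle at
a place where the test function is small.

\begin{Lemma}\label{discrete}
Let $f$ be as in Lemma \ref{density}, and let $\delta_j=N^{\alpha-1}f(j/N)$ for
$1\le j\le N$. Then $K_p(\delta)\le1+o(1)$ as $N\to\infty$.
\end{Lemma}

\begin{proof}
Let $F\in L_{p'}(\T)$ have norm $1$, and put $M=\lfloor\sqrt N\rfloor$. There
is an arc of length $1/M$ on which the integral of $|F|^{p'}$ is at most $1/M$.
Translating $F$ does not change $|\wh F|$, so we may assume that this arc is
$(1-1/M,1)$. Let $G$ be equal to $F$ on $[0,1-1/M]$ and to $0$ on the arc. By
\eqref{trivial},
\[ \|\wh F-\wh G\|_\delta\le(\max f)^{1/2}M^{-1/p'}=o(1). \]

We now regard $G$ as a function on $\R$ supported in $[0,1-1/M]$. The function
$k=\mathcal Ff$ satisfies $k(t)=O(t^{-2})$. So, for $|x|\le1-1/M$, Poisson
summation gives
\[ \sum_j\delta_je(-jx)=N^\alpha\sum_{l\in\Z}k(N(x+l))
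   =N^\alpha k(Nx)+O(N^{\alpha-2}M^2). \]
The error is $O(N^{\alpha-1})=o(1)$, and $\|G\|_1\le1$. Consequently
\begin{align*}
\|\wh G\|_\delta^2
&=\iint G(x)\overline{G(x')}\sum_j\delta_je(-j(x-x'))\,dx\,dx'\\
&=N^\alpha\int|\mathcal FG(Ny)|^2f(y)\,dy+o(1)\le1+o(1),
\end{align*}
by \eqref{dilate} with $\rho=N$. The errors are uniform in $F$.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{interval}]
Let $f$ be as in Lemma \ref{density} and let $\lambda=(K^p-B^p-1)^\alpha$. Take
the random set $A\subset\{1,\dots,N\}$ with weight
$\delta_j=\lambda N^{\alpha-1}f(j/N)$. By Lemma \ref{discrete},
\[ K_p(\delta)^p\le K^p-B^p-1+o(1). \]
We apply Corollary \ref{principle} with $\lambda\max f$ in place of $\lambda$,
and Chebyshev's inequality. With probability tending to $1$,
\[ K_p(A)\le K\qquad\text{and}\qquad|A|=\Big(\lambda\int f+o(1)\Big)N^\alpha. \]
Thus $\underline\beta_p(K)\ge\lambda\int f$. The number $\lambda$ does not
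depend on $f$, so Lemma \ref{density} gives
$\underline\beta_p(K)\ge\lambda\sigma_p\ge\sigma_p(K^p-C_p)^\alpha$.
\end{proof}

\section{From finite to infinite sets}

The right weight on the positive integers is $c_\alpha(j)$, because of the
following inequality. It belongs to the contractive Hardy--Littlewood
inequalities of \cite{Ll,BKSZ}. For the reader's convenience we reproduce the
argument of Llinares \cite{Ll}, with the weights that we need.

Let $d\omega$ be the area measure on the unit disc $\D$, normalized to have
total mass $1$. We use two cases of the theorem of Kulikov \cite{Ku} on
contractive embeddings of Hardy and Bergman spaces (see also
\cite[Theorem A]{Ll}): every polynomial $h=\sum b_jz^j$ satisfies
\begin{align}
\Big(\int_\D|h|^{2p}d\omega\Big)^{1/(2p)}&\le\|h\|_p,\label{Ku1}\\
\Big(\int_\D|h|^{4p/(p+2)}d\omega\Big)^{(p+2)/(2p)}
&\le\sum_j\frac{|b_j|^2}{c_{1+\alpha}(j)}.\label{Ku2}
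\end{align}
We also use the Hardy--Stein identity
\begin{equation}\label{HS}
\frac d{dr}\Big|_{r=1}\int|h(r\zeta)|^pdm(\zeta)
=\frac{p^2}2\int_\D|h'|^2|h|^{p-2}d\omega.
\end{equation}

\begin{Prop}\label{hardy}
Every polynomial $h=\sum a_jz^j$ satisfies
\[ \|h\|_p^2\le\sum_j\frac{|a_j|^2}{c_\alpha(j)}. \]
Consequently, the weight $(c_\alpha(j))_{j\ge0}$ has $\Lambda(p)$ constant at
most $1$.
\end{Prop}

\begin{proof}
Among the polynomials of degree at most $d$ with $\sum|a_j|^2/c_\alpha(j)=1$,
choose one for which $D=\|h\|_p$ is largest. Put
$S=\sum j|a_j|^2/c_\alpha(j)$. If $S=0$, then $h$ is constant and $D=1$, so
suppose that $S>0$. For every $r>0$,
\[ \int|h(r\zeta)|^pdm(\zeta)
   \le D^p\Big(\sum_j\frac{r^{2j}|a_j|^2}{c_\alpha(j)}\Big)^{p/2}, \]
with equality at $r=1$. The derivatives of the two sides agree there, so
\eqref{HS} gives
\[ \int_\D|h'|^2|h|^{p-2}d\omega=\alpha D^pS. \]
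We estimate the left side by H\"older's inequality with exponents $2p/(p+2)$
and $2p/(p-2)$, and then apply \eqref{Ku2} to $h'$ and \eqref{Ku1} to $h$.
Since $c_{1+\alpha}(j-1)=jc_\alpha(j)/\alpha$, we obtain
\[ \alpha D^pS\le D^{p-2}\sum_{j\ge1}\frac{j^2|a_j|^2}{c_{1+\alpha}(j-1)}
   =\alpha D^{p-2}S. \]
Hence $D\le1$.

For the last assertion take $a_j=c_\alpha(j)\wh F(j)$ for $j\le d$, and let
$U=\sum_{j\le d}c_\alpha(j)|\wh F(j)|^2$. Then
$U=\int F\bar h\le\|F\|_{p'}U^{1/2}$, and we let $d\to\infty$.
\end{proof}

Let $\Delta_kF$ be the part of the Fourier series of $F$ with frequencies in
$I_k=[2^k,2^{k+1})$. For $1<r\le2$, Minkowski's inequality and the
Littlewood--Paley theorem \cite[Chapter XV]{Zy} give
\begin{equation}\label{LP}
\Big(\sum_k\|\Delta_kF\|_r^2\Big)^{1/2}
\le\Big\|\Big(\sum_k|\Delta_kF|^2\Big)^{1/2}\Big\|_r\le L\|F\|_r,
\end{equation}
with a constant depending on $r$. We fix $L=L(p)\ge1$ that serves for both
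$r=p'$ and $r=q'$. This factor will reach only the last two terms of
\eqref{three}. The main terms of the blocks combine exactly, and Proposition
\ref{hardy} is applied to all the blocks together.

\begin{proof}[Proof of the lower bound in Theorem \ref{infinite}]
Let $\lambda=(K^p-C_p)^\alpha$ and let $k_0$ be large. Take the random set $A$
with weight
\[ \delta_j=\begin{cases}\lambda c_\alpha(j)&\text{if }j\ge2^{k_0},\\
0&\text{otherwise.}\end{cases} \]
By Proposition \ref{hardy} we have $K_p(\delta)^p\le K^p-C_p$. By the strong
law of large numbers, almost surely
\[ A(x)\sim\sum_{j\le x}\delta_j\sim\frac{\lambda x^\alpha}{\Gamma(1+\alpha)}. \]

The block $I_k$ has $n=2^k$ elements, and on it
$\delta_j\le\lambda'n^{\alpha-1}$, where $\lambda'$ depends only on $\lambda$
and $p$. So Proposition \ref{transfer} applies to each block. With probability
at least $1-\sum_{k\ge k_0}2^{1-k}>0$, its conclusion holds for all $k\ge k_0$.
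We fix a set $A$ for which this happens and $A(x)$ has the above asymptotics.

Let $F\in L_{p'}(\T)$. In the block $I_k$ we apply \eqref{three} to
$\Delta_kF$, and then we take the $\ell_2$ norm over $k\ge k_0$. By the
triangle inequality and \eqref{LP},
\[ \|\wh F\|_A\le\|\wh F\|_\delta+LB\|F\|_{q'}
   +L\Big(\sup_{k\ge k_0}\eta_{2^k}\Big)\|F\|_{p'}. \]
Both $\sup_j\delta_j$ and $\sup_{k\ge k_0}\eta_{2^k}$ tend to $0$ as
$k_0\to\infty$. Hence Lemma \ref{powers} gives
\[ K_p(A)^p\le K^p-C_p+(LB)^p+o(1)=K^p-2+o(1), \]
and $K_p(A)\le K$ once $k_0$ is large enough.
\end{proof}

\begin{Rem}\label{bounds}
We can now justify \eqref{sigmabounds}. Clearly
$\gamma_p(K)\le\overline\beta_p(K)$, so the lower bound follows from Theorems
\ref{interval} and \ref{infinite} on letting $K\to\infty$.

For the upper bound, let $\nu$ be a probability measure on $[0,1]$ such that
$M\nu$ is admissible, with $M>0$, and put $k=\lceil p/2\rceil$. Taking $g=1$ in
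\eqref{adm} and using $|\mathcal F\nu|\le1$, we get
\[ M^{-p/2}\ge\int|\mathcal F\nu|^p\ge\int|\mathcal F\nu|^{2k}. \]
By Plancherel's theorem, the last integral is the square of the $L_2$ norm of
the $k$-fold convolution of $\nu$. This convolution is a probability density on
$[0,k]$, so the integral is at least $1/k$. Therefore $M\le k^{2/p}$.
\end{Rem}

\end{document}
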